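\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{centroid}{Centroid Theorem}
\DeclareMathOperator{\Out}{\mathsf{Out}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\hull}{Hull}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\cB}{\mathcal B}
\newcommand{\hT}{\widehat T}
\newcommand{\eps}{\varepsilon}

\title{Centroids and the rapid decay property for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Out(F_n)$ and $\Aut(F_n)$ have the rapid decay property. To each triangle in the group we attach a free factor which each of the three sides determines up to polynomially many choices. The construction combines hyperbolicity of relative free splitting complexes with the combinatorics of words of low complexity.
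\end{abstract}

\section{Introduction}

A finitely generated group has the \emph{rapid decay property} if there is a constant $C$ such that $\|f*g\|_2\le r^C\|f\|_2\|g\|_2$ whenever $r\ge2$ and $f$ is supported in the ball of radius $r$. The property was established for free groups by Haagerup \cite{Haa}, for hyperbolic groups by Jolissaint and de la Harpe \cite{Jol,dlH}, and for mapping class groups by Behrstock and Minsky \cite{BM}; see the survey \cite{Cha}. To our knowledge it was open for $\Out(F_n)$ in every rank $n\ge3$.

\begin{theoremA}
For every $n$, the group $\Out(F_n)$ has the rapid decay property.
\end{theoremA}

The property passes to direct products and to finitely generated subgroups \cite{Jol}. The group $\Aut(F_n)$ embeds in $\Out(F_{n+1})$, and for $n\ge2$ an extension with kernel $F_n$ and quotient $Q$ embeds in $\Aut(F_n)\times Q$. Hence:

\begin{corollaryB}
The group $\Aut(F_n)$ has the rapid decay property, as does every finitely generated subgroup of $\Out(F_n)$. If $1\to F_n\to E\to Q\to1$ is exact, $n\ge2$, and $Q$ has the rapid decay property, then so does $E$.
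\end{corollaryB}

In \cite{HM2}, Handel and Mosher carry a theorem about bounded cohomology from mapping class groups to $\Out(F_n)$, by finding one suitable hyperbolic action for each subgroup. Rapid decay requires control of all triangles in the group at once. Behrstock and Minsky obtain that control from the Masur--Minsky hierarchy and distance formula \cite{MM}, which yield a centroid for each triangle. Our main geometric result is a substitute for that centroid which uses no distance formula. Its statement needs a few definitions.

\paragraph{Bases and factors.}
Let $G=A*F_k$ be a free group of rank $n$, where $A$ is a possibly trivial free group with a fixed free basis. A \emph{basis} is an ordered free basis of $G$ which begins with that of $A$. The \emph{$x$-word} of $g\in G$ is its reduced word in the basis $x$. A \emph{free splitting} is a nontrivial minimal simplicial $G$-tree with trivial edge stabilizers in which $A$ fixes a vertex. A \emph{factor} is a nontrivial vertex stabilizer of a free splitting. Up to conjugacy and change of basis, a factor is $A*F_j$ or $F_j$.

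\paragraph{Polynomial bounds.}
Throughout, $r\ge2$ is a parameter. A quantity is \emph{bounded} if it is bounded in terms of $n$. It is \emph{polynomial} if it is at most $r^C$, where $C$ depends only on $n$ and on the exponents in the hypotheses at hand. Statements of this kind are only ever nested a bounded number of times.

A word is \emph{$r$-small} if it has length at most $2^r$, contains no $r$th power of a nonempty word, and has at most $r\ell$ distinct subwords of each length $\ell\ge1$. It is \emph{small} if it is $r^C$-small. An element or a basis is \emph{small in $x$} if its $x$-words are small. By Proposition~\ref{small}, this relation between bases is symmetric and transitive.

An object is \emph{visible} from some data if it belongs to a list of polynomial length which depends only on the data, on $r$, and on the exponents, and does so equivariantly. Visibility is transitive. Automorphisms act freely on bases, so any choice that depends on a basis can be made equivariantly.

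\begin{centroid}
Let $k\ge2$ and let $x,y,z$ be pairwise small bases. There is a factor $B$, not conjugate to $A$, and noncyclic unless $n=2$, such that:
\begin{enumerate}
\item The conjugacy class of $B$ is visible from each of $(x,y)$, $(y,z)$ and $(x,z)$. When $A=1$, the lists depend only on the conjugacy classes of the two bases.
\item A conjugate of $B$ is generated by a subset of a basis which is small in $x$.
\end{enumerate}
\end{centroid}

\subsection*{Methods of proof}

Theorem A follows from the Centroid Theorem by induction on $k$, in Section~\ref{S2}. As in \cite{HM2}, the one-edge case $k=1$ requires its own argument, which takes place in a tree.

Section~\ref{S3} attaches a \emph{hull} to each pair of bases. It consists of the products of polynomially many subwords, and it behaves like a convex set. In Section~\ref{S4} we show that each side of a triangle sees a basis which lies in the hulls of all three sides and is near the center of the triangle in the free splitting complex. There are then two cases. If two of these three bases are far apart, a long word in their hull runs around a proper factor, and a minimal such factor is visible from all three sides (Section~\ref{S5}). If they are close, a folding argument produces a free splitting visible from all three sides (Section~\ref{S6}).

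Several ingredients are borrowed. The counting argument for centroids comes from \cite{BM,Sap}, and the one for extensions from \cite{Jol,Gar}. Lemma~\ref{words}(2) is the Lempel--Ziv factorization \cite{ZL}, estimated as in \cite{RRRS} and used as in \cite{KP}. Measuring automorphisms by powers of subwords is due to Alibegovi\'c \cite{Ali}. Lemma~\ref{slides} is a form of compressed folding, as in \cite{L}. The shadows of Section~\ref{S4} are essentially the hyperplanes of Guirardel's core \cite{Gui}.

\paragraph{Prerequisites from the theory of $\Out(F_n)$.}
We use Stallings folds \cite{Sta} and the basic properties of free factor systems \cite{BFH}, together with two further results. Let $\FS$ be the graph of free splittings of $G$, with edges given by collapse.

\begin{fact}[\cite{HM13,HM14,Hor}]\label{FS}
If $k\ge2$ then $\FS$ is hyperbolic. Suppose that an equivariant simplicial map between subdivided free splittings collapses no edge and has at least two gates at every vertex. Then every sequence of folds which factors it lies at bounded Hausdorff distance from a geodesic of $\FS$.
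\end{fact}

\begin{fact}[\cite{AKB}]\label{AKB}
There is a constant $C=C(n)$ such that the Lipschitz metric on outer space satisfies $d(X\phi,X)\le C\,d(X,X\phi)$ for every point $X$ and every $\phi\in\Out(F_n)$.
\end{fact}

Indeed, \cite{AKB} bounds $d(Y,X)$ by $C\,d(X,Y)$ plus a difference of two values of an $\Out(F_n)$-invariant function.

\section{Small words and the reduction of Theorem A}\label{S2}

\subsection{Combinatorics of small words}

Suppose that some letters of a bounded alphabet are declared to be \emph{counted}. The \emph{weight} of a word is its number of counted letters.

\begin{lemma}\label{words}
Let $W$ be a small word.
\begin{enumerate}
\item If a subword has weight $\ell$ and begins with a counted letter, then the starting points of two of its occurrences are separated by weight at least $\ell$ divided by a polynomial.
\item $W$ divides into polynomially many \emph{blocks}, each of which is a letter or a subword of the part of $W$ preceding it. Call the endpoints of the blocks \emph{breaks}. Every subword has an occurrence which meets a break.
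\item Only polynomially many subwords have polynomial weight and begin and end with counted letters.
\item Fix a constant $c$. Consider the subwords $pq=qp'$ in which $p$ is nonempty, $q$ begins with a counted letter, and the weight of $p$ is at most $c$ times that of $q$. Up to cyclic permutation there are polynomially many such $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $r$ so that $W$ is $r$-small. If the starting points in (1) are separated by a word $p$ of weight $j$, then $W$ contains $p^{\lfloor\ell/j\rfloor}$. Thus $j>\ell/r$.

For (2), choose each block as long as possible. Let $P$ be the set of starting points of the blocks with length in $[\ell,2\ell)$, omitting the boundedly many within $3\ell$ of an end of $W$. For $p\in P$, the word of length $2\ell$ starting at $p$ does not occur entirely before $p$. Consider the $\ell|P|$ subwords of length $3\ell$ which start in the intervals $(p-\ell,p]$. If two of them are equal as words, they must overlap. By (1), with all letters counted, each word is repeated at most $r+1$ times among them. Hence $|P|\le3r(r+1)$, and we sum over the powers of two $\ell\le2^r$. The leftmost occurrence of any subword meets a break.

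A subword as in (3) is determined by a break and by its weights on the two sides of that break.

For (4), take an occurrence of $pq$ which meets a break, and a power of two $\ell$ such that $q$ has weight in $[\ell,2\ell)$. The first copy of $q$ contains a subword $q'$ of weight $\lceil\ell/2\rceil$, beginning and ending with counted letters, whose position, measured by weight from the break, is a multiple of $\lceil\ell/2\rceil$. Given the break and $\ell$, there are boundedly many choices for $q'$. By (1) there are polynomially many choices for the occurrence of $q'$ obtained by shifting by $p$. The word between the two starting points is a cyclic permutation of $p$.
\end{proof}

\subsection{Centroids in a free group}

The median of three points of a tree need not be visible, since the sides may have length $2^r$. We replace it by a nearby point.

\begin{proposition}\label{fiber}
Suppose that three vertices of the Cayley tree of a free group are pairwise joined by small words. Then some vertex is visible from each pair, equivariantly under left translation.
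\end{proposition}

\begin{proof}
Assume that the sides are $r$-small, and let $b$ be the median. Orient each side and divide it into blocks. Let $\rho$ be the maximum, over the three sides, of the distance from $b$ to the nearest break of that side. If $\rho<4r^2$ then $b$ is visible from each side, so assume otherwise. By naming a break, a power of two and a bounded multiple of it, each side can locate $b$ and estimate $\rho$ with error at most $\rho/10$.

Suppose that the maximum occurs on the side oriented from $p$ to $q$, and let $o$ be the third vertex. Let $I\subset[p,q]$ be the segment of radius $\rho$ about $b$, and let $I^+=I\cap[b,q]$. We claim that each side sees a segment $J\supset I^+$ of length at most $10\rho$ with $r$-small label.

This is clear for $[p,q]$ and $[o,q]$. For $[p,o]$, observe that $I$ lies in one block of $[p,q]$, so that its label occurs in $[p,b]\subset[p,o]$. Thus the label occurs in one of polynomially many subwords $W$ of $[p,o]$, of length at most $10\rho$, situated around breaks. This side also sees a subsegment $I'\subset I\cap[p,b]$ of length at least $\rho/2$. The label of $I'$ occurs in $W$ polynomially many times, by Lemma~\ref{words}(1). Aligning the correct occurrence with $I'$ places $W$ in the tree as a segment $J\supset I$. This proves the claim.

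Let $L$ be the largest power of two with $4r^2L\le\rho$, and read words toward $q$. Among the first $2rL+1$ subwords of $I^+$ of length $2L$, two are equal. Extend them to the right for as long as they agree. As there are no $r$th powers, they cease to agree inside $I^+$. Let $\mu$ be the endpoint of one of the extensions. For each $\ell\le2L$, the word of length $\ell$ ending at $\mu$ is \emph{special} in $J$, meaning that it has two different continuations in $J$.

Let $s(\ell)$ be the number of special words of length $\ell$ in $J$. In passing from length $\ell$ to $\ell+1$, the number of subwords grows by at least $s(\ell)-1$. So $s(\ell)\le2r+1$ for some $\ell\in[L,2L)$ depending only on $J$ and $L$. These special words occur in $J$ polynomially many times, by Lemma~\ref{words}(1). Therefore $\mu$ is visible.
\end{proof}

\subsection{Proof that the Centroid Theorem implies Theorem A}

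For $A\ne1$ let $H(A,k)$ be the group of automorphisms of $G$ which fix $A$ pointwise, and let $H(1,k)=\Out(F_k)$. An element is \emph{small} if it has a representative taking the standard basis to a small basis. For a group $H$ with such a notion of smallness, consider the assertion that
\begin{equation}\tag{$*$}
\sum_{g,g'\in H}f_1(g)f_2(g')f_3(gg')\le r^C\,\|f_1\|_2\|f_2\|_2\|f_3\|_2
\end{equation}
for all nonnegative functions supported on small elements. Products and inverses of small elements are small, by Proposition~\ref{small}.

\paragraph{Extensions.} Suppose that $H\to Q$ has kernel $N$, that small elements have small images, and that elements of $N$ which are small in $H$ are small in $N$. Then $(*)$ for $N$ and $Q$ implies $(*)$ for $H$. Indeed, for small $s,s'$, the part of the sum with $g\in Ns$ and $g'\in Ns'$ equals
$$\sum_{a,a'\in N}f_1(as)\,f_2(s^{-1}a'ss')\,f_3(aa'ss').$$
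Bound this by $(*)$ for $N$, and apply $(*)$ for $Q$ to the $\ell^2$ norms of the $f_i$ on the fibers.

\paragraph{Centroids.} Let $H$ act on a set with boundedly many orbits, and suppose that $(*)$ holds for the stabilizer $H_0$ of each orbit representative $c$. Suppose that for all small $g,g'$ some point $\alpha^{-1}c$, with $\alpha$ small, is visible from each pair among $1,g,gg'$. Then $(*)$ holds for $H$.

To see this, treat one orbit at a time, and let $\alpha,\beta,\gamma$ range over small representatives of right cosets of $H_0$. Write $g=\alpha^{-1}h\beta$ and $g'=\beta^{-1}h'\gamma$, with $h,h'\in H_0$ small. Put $F_i(\alpha,\beta,h)=f_i(\alpha^{-1}h\beta)$ if $\alpha^{-1}c$ is on the list of $(1,\alpha^{-1}h\beta)$, and put $F_i=0$ otherwise. Then $\|F_i\|_2^2$ is at most a polynomial times $\|f_i\|_2^2$. The sum in $(*)$ is at most
$$\sum_{\alpha,\beta,\gamma}\ \sum_{h,h'}F_1(\alpha,\beta,h)\,F_2(\beta,\gamma,h')\,F_3(\alpha,\gamma,hh').$$
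Let $M_i$ be the matrix with entries $\|F_i(\alpha,\beta,\cdot)\|_2$. By $(*)$ for $H_0$, the last sum is at most a polynomial times $\operatorname{tr}(M_1M_2M_3^{\,t})$, and this trace is at most $\prod\|F_i\|_2$. When $H_0$ is trivial, smallness of $\alpha$ is not needed.

\paragraph{The induction.} We prove $(*)$ for all $H(A,k)$ by induction on $k$, treating $A=1$ first for each $k$. By Proposition~\ref{fiber}, $(*)$ holds for free groups. The group $H(1,1)$ is finite. For $A\ne1$, the maps $t\mapsto u^{-1}tv$ form a subgroup $A\times A$ of index two in $H(A,1)$. This settles $k=1$.

For $k\ge2$, by the Centroid Theorem it suffices to treat the stabilizer of the conjugacy class of a standard factor $B$.
\begin{itemize}
\item Suppose that $B=A*F_j$ with $0<j<k$, and that $B$ is noncyclic. The stabilizer maps to $H(A,j)$ with kernel $H(B,k-j)$.
\item Suppose that $n=2$. The stabilizer is virtually generated by a Nielsen automorphism, so it has polynomially many small elements.
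\item Suppose that $A\ne1$ and $B=F_j$ with $2\le j\le k$. The stabilizer maps to $H(1,j)$. An element of the kernel acts on $B$ by $b\mapsto ubu^{-1}$ for a unique $u\in G$. Extend it to $G*\langle t\rangle$ by $t\mapsto ut$. This embeds the kernel in $H(A*t^{-1}Bt,\,k-j+1)$.
\end{itemize}
These maps and identifications preserve smallness, because the conjugators involved are prefixes of small words. This completes the induction.

\paragraph{Conclusion.} An element of $\Out(F_n)$ of word length at most $r$ is small. Its words have programs of length $O(r)$ in the sense of Section~\ref{S33}. Also, by bounded cancellation, each generator increases the largest power occurring in a word by a bounded amount.

Let $f_0\ge0$ be supported in the ball of radius $r$, and put $f_{j+1}=f_j^**f_j$. By $(*)$ we have $\|f_{j+1}\|_2\le(2^{j+1}r)^C\|f_j\|_2^2$. The operator norm of $f_0$ equals $\lim_j\|f_j\|_2^{1/2^j}$, which is at most $(4r)^C\|f_0\|_2$. Taking absolute values handles general functions. \qed

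\section{Folds and hulls}\label{S3}

Let $T_x$ be the Cayley tree of the basis $x$. Let $\hT_x$ be the result of collapsing the edges labelled by letters of $A$; its vertex set is $G/A$. The \emph{relative length} of a word is its number of letters outside $A$. Two bases are \emph{close} if each has polynomial relative length in the other. A \emph{Grushko tree} is a free splitting, such as $\hT_x$, whose nontrivial vertex stabilizers are conjugates of $A$.

\subsection{Inverting Lipschitz maps}

\begin{lemma}\label{inverse}
Let a noncyclic free group of bounded rank act on simplicial trees $T,T'$ with trivial edge stabilizers, no global fixed point, the same elliptic subgroups, and at most $L\ge2$ orbits of edges. If $f\colon T\to T'$ is equivariant and $L$-Lipschitz, then $d(p,q)\le L^C(d(fp,fq)+1)$ with $C$ bounded.

In particular, if $x$ has length, or relative length, at most $L$ in $y$, then $y$ has length, respectively relative length, at most $2L^C$ in $x$.
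\end{lemma}

\begin{proof}
We allow distortion by bounded powers of $L$. So we may assume that the trees are minimal, and that each quotient graph of groups consists of a central vertex, some loops, and one edge leading to each nontrivial vertex group. Then $T'=T\phi$, where $\phi$ restricts to a conjugation on each vertex group.

Replace the vertex groups by roses with edges of length $\eps$, obtaining a marked graph $X$. For small $\eps$, the map $f$ yields an $L^C$-Lipschitz change of marking $X\to X\phi$. Fact~\ref{AKB} yields one in the other direction, with an exponent independent of $\eps$. It sends each small rose near its counterpart, and so gives an equivariant $L^C$-Lipschitz map $f'\colon T'\to T$.

Given $p\in T$, choose two noncommuting hyperbolic elements which move $p$ a bounded distance. They move $f'f(p)$ by at most a bounded power of $L$, and their axes have bounded overlap. Hence $f'f(p)$ is within a bounded power of $L$ of $p$, and the inequality follows.
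\end{proof}

\subsection{Slides}

Subdivide the rose of $x$ and label its petals by the $y$-words of $x$. A graph obtained from it by folds is an \emph{intermediate graph} for $x\to y$. We count the base vertex as a natural vertex. There are boundedly many natural edges, and the label of each is a subword of the $y$-word of an element of $x^{\pm1}$. Only the base vertex can be a leaf. The rose of $A$ remains embedded at the base vertex, so each spanning tree determines a basis, which we call a \emph{tree basis}.

An \emph{arc} is a subpath of a natural edge. A \emph{slide} folds an arc $e$ onto a path $p$ which has the same label and initial vertex and which does not cross $e$. If we replace $e$ by an unlabelled edge $\hat e$ from the end of $p$ to the end of $e$, then the result of the slide is obtained by collapsing $\hat e$.

\begin{lemma}\label{slides}
Suppose that the logarithm of the length of $x$ in $y$ is polynomial. Then polynomially many slides $\Gamma_0\to\dots\to\Gamma_N$ carry the rose of $x$ to the rose of $y$. In each of them the path $p$ lies in an immersed subgraph.
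\end{lemma}

\begin{proof}
We show by induction on rank that a connected subgraph $\Delta$, made of boundedly many arcs, can be made immersed by polynomially many slides within $\Delta$. Mark the endpoints of those arcs. At all later times, the branch points and the images of the marked points divide $\Delta$ into boundedly many arcs.

Suppose that the core of $\Delta$ is immersed or empty. Take the other arcs one at a time, moving outward, and slide each as far as possible along the part already immersed. This takes boundedly many slides.

Otherwise, let $e$ be the longest arc in the core. The components of its complement in the core have smaller rank, so we can make them immersed. Slide both ends of $e$ along them as far as possible. If part of $e$ survives, then the only remaining fold in the core is between its two ends, and one more slide makes the core immersed. If nothing survives, the length of the core has decreased by a definite factor, and we repeat. There are polynomially many repetitions.
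\end{proof}

\subsection{Hulls and change of basis}\label{S33}

For $E\subset G$, we write $g\in\hull_x(E)$ if $g$ is a product of polynomially many subwords of $x$-words of elements of $(E\cup x)^{\pm1}$. The $x$-word of $g$ is then a concatenation of polynomially many such subwords. So its subwords lie in the hull as well. If the elements of $E$ are small in $x$, then so is $g$.

\begin{lemma}\label{hull}
Under the hypothesis of Lemma~\ref{slides}:
\begin{enumerate}
\item Each prefix of the $x$-word of $g$ equals a prefix of the $y$-word of $g$ times an element of $\hull_y(x)$.
\item $\hull_x(E\cup y)=\hull_y(E\cup x)$ for every $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Follow a reduced loop, and a vertex on it, through one slide. Substitute $p\hat e$ for $e$. No crossings of $\hat e$ cancel. Between two such crossings, a reduced path acquires at most one copy of $p^{\pm1}$ at each end. So in the universal cover, the image of the vertex is joined to the tightened path by a subpath of $p^{\pm1}$. Adding these errors over all the slides proves (1).

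The hypothesis is symmetric, by Lemma~\ref{inverse}. Since a subword is a quotient of two prefixes, (2) follows.
\end{proof}

We write $\hull(x,y)$ for $\hull_x(y)=\hull_y(x)$. By (2), if $m,m'$ are bases contained in $\hull(x,y)$, then $\hull(m,m')\subset\hull(x,y)$. In the same way, $\hull(x,y)$ is closed under taking subwords of $m$-words.

A \emph{program} is a sequence of reduced words, each of which is a letter or the reduced product of two subwords of earlier terms or their inverses. A word in a program of length $N$ has length at most $2^N$. It has at most $2N\ell$ subwords of length $\ell$, because for $\ell\ge2$ each of them, or its inverse, crosses the junction in some term. Conversely, a small word has a polynomial program, by Lemma~\ref{words}(2).

\begin{proposition}\label{small}
Suppose that $x$ is small in $y$. Then $y$ is small in $x$, and every element which is small in $x$ is small in $y$.
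\end{proposition}

\begin{proof}
If $\delta^j$ is a subword of an $x$-word of $y$, then $\delta^j\in\hull_y(x)$. The $y$-word of $\delta^j$ contains a $j$th power, so $j$ is polynomial. The same argument bounds the powers in the second assertion. It remains to find polynomial programs.

By Lemma~\ref{hull}(1), one step of an $x$-program can be imitated by polynomially many steps of a $y$-program which contains $x$. This proves the second assertion.

For the first, let $b_i$ be a tree basis of $\Gamma_i$, with $b_0=x$ and $b_N=y$. We claim that $b_{i+1}$ has a polynomial $b_i$-program. It suffices to show that the path $p$ of the slide is small as a word in the boundedly many arcs of $\Gamma_i$. The label of $p$ is small, and this bounds the length and the powers of $p$. A subpath consisting of $\ell$ arcs has a label which occurs meeting a break of the label of $p$. Since the subgraph is immersed, the subpath is determined by the break, the arc which meets it, the index of that arc in the subpath, and the position of its label. By Lemma~\ref{words}(1) there are polynomially many such positions. This proves the claim.

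By Lemma~\ref{inverse}, the logarithms of the lengths of the $b_i$ in $x$ have a common polynomial bound. So an $x$-program containing $b_i$ extends to one containing $b_{i+1}$ by adding polynomially many steps. Now sum over $i$.
\end{proof}

From now on all the bases under discussion are small in one another, unless we say otherwise.

\subsection{Normalized bases}

Suppose that $A=1$ and $k\ge2$, and let $\xi$ be a triple of distinct points of $\partial G$. For a basis $w$, let $o_w^{-1}$ be the median of $\xi$ in $T_w$. Then $w^\xi=o_w^{-1}wo_w$ is the unique conjugate of $w$ for which that median is the vertex $1$.

\begin{lemma}\label{normal}
If $y=y^\xi$, then $o_w$ and $w^\xi$ lie in $\hull(y,w)$. In particular $w^\xi$ is small, and it is close to $y$ if $w$ is.
\end{lemma}

\begin{proof}
By Lemma~\ref{hull}(1), the vertex $o_w^{-1}$ is joined by an element of the hull to each of the three lines spanned by $\xi$ in $T_y$. One of these three paths in $T_y$ passes through the median $1$.
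\end{proof}

Write $m\in[x,y]$ if $m^\xi\subset\hull(x^\xi,y^\xi)$. By the lemma this does not depend on $\xi$, so it is a relation among conjugacy classes of bases. To \emph{normalize by $x$} is to take $\xi=(x_1^{-\infty},x_1^{\infty},x_2^\infty)$. Then $x^\xi=x$, and $x_1$ is cyclically reduced in each $w^\xi$.

If $A\ne1$, we put $w^\xi=w$. In both cases, after normalizing by $x$, the map $\hT_x\to\hT_w$ satisfies the hypothesis of Fact~\ref{FS}, and its intermediate graphs have no leaves.

\subsection{Free factor supports}

Call a free factor system \emph{small} if its factors are conjugate to subgroups generated by disjoint subsets of a small free basis.

\begin{lemma}\label{support}
Given boundedly many subgroups, each with boundedly many small generators, the least free factor system which carries them is small.
\end{lemma}

\begin{proof}
Let $\Delta$ be the disjoint union of the Stallings cores of the subgroups. Its natural edges have small labels. Suppose that the system is proper. Join the cores of its factors by arcs with nonempty reduced labels, obtaining a graph whose map to the rose is a homotopy equivalence. Then $\Delta$ lifts to this graph and misses an edge.

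Fold one pair of edges at a time, and stop at the last graph in which $\Delta$ misses an edge. This graph has no leaves, and $\Delta$ covers all but at most two of its edges. So its natural edges have small labels, and so do those of the image of $\Delta$. That image defines a small proper system carrying the subgroups. Now use induction on rank in each of its factors.
\end{proof}

If $B$ is a factor with boundedly many small generators, then conclusion (2) of the Centroid Theorem holds for $B$. To see this, apply the lemma to $A$ and $B$; if $B$ contains a conjugate of $A$, apply it again inside $B$. Conjugate by small elements so that a subset of the resulting free basis generates $A$. Then replace that subset by the fixed basis of $A$.

\section{Visible medians}\label{S4}

\subsection{Splittings common to two fold paths}

The identity of $G/A$ extends to a map $\hT_x\to\hT_y$, which is simplicial after subdividing $\hT_x$. The image of an edge is its \emph{$y$-path}. An \emph{intermediate tree} for $x\to y$ is a $G$-tree $R$ through which this map factors by equivariant simplicial surjections. The \emph{base vertices} of $R$ are the images of the points of $G/A$. They count as natural vertices, and all other vertices have trivial stabilizer.

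An edge $h$ of $\hT_z$ divides $G/A$ into two parts. Its \emph{shadow} $\Sh_y(h)$ is the smallest subtree of $\hT_y$ which contains the $y$-path of $h$ and all edges whose endpoints lie in different parts. Call two edges of $R$ \emph{separated} if no shadow contains both of their images.

\begin{lemma}\label{transfer}
Let $R$ be intermediate for $x\to y$, and let $S$ be a one-edge splitting of one of the following kinds.
\begin{itemize}
\item[(a)] $S$ is dual to a natural edge of $R$ containing edges $\eps_1,\eps,\eps_2$, in this order, with $\eps$ separated from both $\eps_1$ and $\eps_2$.
\item[(b)] $S$ is dual to the new edge in a blow-up of a non-base vertex $v$, along a partition of the edges at $v$ in which edges from different parts are separated. Let $s\in G/A$ be the image of $v$.
\end{itemize}
Then there is an intermediate tree $R'$ for $x\to z$ such that $S$ is dual, in case (a), to an edge of $R'$, and in case (b), to the new edge in a blow-up of $R'$ at a vertex over $s$. The two resulting maps $G/A\to S$ agree.
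\end{lemma}

\begin{proof}
We first find a \emph{witness} in $\hT_z$ which lies on the $z$-path of every edge of $\hT_x$ that crosses the given edge of $S$.

In case (a), identify the three edges with their images, and let $p,q$ be the outer endpoints of $\eps_1,\eps_2$. Some edge $h$ of the geodesic from $p$ to $q$ in $\hT_z$ has a $y$-path containing $\eps$. Then $\Sh_y(h)$ contains neither $\eps_i$. So $h$ separates all the vertices beyond $\eps_1$ from all the vertices beyond $\eps_2$. The witness is $h$.

In case (b) the witness is $s$. Indeed, suppose that the geodesic from $p$ to $q$ in $\hT_y$ passes through $s$ along two separated edges. If the geodesic in $\hT_z$ missed $s$, then some edge would separate $s$ from $p$ and $q$, and its shadow would contain both of those edges.

These separation properties also show that an edge of $\hT_x$ which crosses several edges of $S$ meets their witnesses in the same order. Subdivide $\hT_x$ over $\hT_z$ and cut it at the witness of each crossing, removing an open edge in case (a) and splitting a point in case (b). Each component belongs to a vertex $\nu$ of $S$. Let $K_\nu\subset\hT_z$ be the union of the images of the components belonging to $\nu$. A path in $\hT_x$ which leaves $\nu$ must return across the same edge of $S$, and hence at the same point of $\hT_z$. So $K_\nu$ is a tree.

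Take the disjoint union of the $K_\nu$, and for each edge of $S$ add an edge joining the two corresponding cut points. This gives a tree which collapses to $S$. In case (a) it is $R'$. In case (b) we obtain $R'$ by collapsing the added edges.
\end{proof}

\subsection{Adapted bases}

Let $S$ be a one-edge splitting, with a chosen vertex fixed by $A$ and a chosen edge at that vertex. Let $B$ be the stabilizer of the vertex, so that $G=B*\langle t\rangle$ or $G=B*B'$. A basis is \emph{adapted} if it has the respective form
$$(b,\ u^{-1}tv)\qquad\text{or}\qquad(b,\ u^{-1}b'u),$$
where $b$ and $b'$ are bases of $B$ and $B'$, and $u,v\in B$. If $S$ is dual to an edge of an intermediate graph, then a suitable tree basis is adapted.

\begin{lemma}\label{project}
For each basis $z$ there is an adapted basis $z_S$ such that $z_S\subset\hull_z(w)$ for every adapted basis $w$.
\end{lemma}

\begin{proof}
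Let $K$ be the subtree of $T_z$ spanned by $B$. The labels of the natural edges of the based graph $B\backslash K$ are subwords of $z$-words of $w$. Choose a spanning tree, and let $b$ be its basis. Let $K'$ be $tK$ in the first case, and the minimal subtree of $B'$ in the second. A shortest path from $K$ to $K'$ is either trivial or contained in every path between them. So its label is a subword of a $z$-word of $w$.

In the first case, extend this path at both ends by paths in lifts of the spanning tree, obtaining an element $u^{-1}tv$. In the second case, extend it at its start, and use the result to conjugate a spanning tree basis of $B'\backslash K'$. All these elements are products of boundedly many subwords of $z$-words of $w$.
\end{proof}

We shall run two inductions in which a basis $w$ is assembled from \emph{parts} and \emph{points}:
\begin{itemize}
\item[(I)] If $A=1$ and $k\ge2$, the part is $w^\xi$ and the point is $o_w$.
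\item[(II)] If $w$ is adapted, the parts are $b$ and possibly $b'$, and the points are $u$ and possibly $v$.
\end{itemize}
We denote any one of the points by $o_w$. The inductions are on $k$. For fixed $k$, normalized bases with $A=1$ come first, then general bases with $A=1$, and then bases with $A\ne1$. Thus the parts always belong to an earlier case. We use two properties of this assembly.
\begin{itemize}
\item[(P1)] Two bases $w,w'$ are mutually small if and only if corresponding parts are mutually small and each $o_w^{-1}o_{w'}$ is small. They are close if and only if corresponding parts are close and each $o_w^{-1}o_{w'}$ has polynomial relative length.
\item[(P2)] We have $w''\subset\hull(w,w')$ provided that each part of $w''$ lies in the hull of the corresponding parts of $w$ and $w'$, and that each $o_w^{-1}o_{w''}$ lies in the hull of their first parts together with $o_w^{-1}o_{w'}$.
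\end{itemize}
In (I) these follow from Lemma~\ref{normal}, after conjugating by $o_w$. In (II) they follow by reading $w'$ in the basis $w$. For instance, $u'^{-1}tv'=(u'^{-1}u)(u^{-1}tv)(v^{-1}v')$ without cancellation.

\subsection{Constructing the medians}

When we speak of a basis $w$ as a point of $\FS$, we mean $\hT_w$.

\begin{proposition}\label{median}
Given $x,y,z$, there is a basis $m$, visible from $(x,y)$, which is contained in $\hull(x,y)$, $\hull(x,z)$ and $\hull(y,z)$. If $k\ge2$ and the bases are normalized by $x$, then $m$ is at bounded distance from the geodesics of $\FS$ joining $x$ to $y$ and $x$ to $z$.
\end{proposition}

\begin{proof}
If $k=0$ or $n=1$, take $m=x$.

\emph{Step 1: Assembly.} Suppose that $x,y,z$ are given by parts and points, as in (I) or (II). By induction choose medians for the parts. For each kind of point, consider the median $o_*$ of $o_x,o_y,o_z$ in the Cayley tree of the first part of $m$. Divide the segment from $o_y$ to $o_x$ into blocks, and let $o$ be the first break at or after $o_*$. Then $o$ is visible from $(x,y)$.

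The segment $[o_x,o]$ lies in $[o_x,o_y]\cap[o_x,o_z]$. The segment $[o_y,o]$ consists of an initial part of $[o_y,o_z]$, followed by at most one block, which is a letter or a subword of that initial part. By (P2), the assembled basis is as required.

\emph{Step 2: Finding a splitting.} By Step 1 in case (I), we may assume that the bases are normalized by $x$. The \emph{cost} of a path in $T_y$ is the least number of letters and subwords of $y$-words of $z^{\pm1}$ needed to spell it.

We apply Lemma~\ref{transfer} to the Cayley trees, ignoring $A$. If an edge $h$ of $T_z$ separates the endpoints of an edge of $T_y$, then those endpoints are joined to $h$ by subwords of a $z$-word of $y^{\pm1}$. By Lemma~\ref{hull}, paths in a shadow therefore have polynomial cost. So there is a polynomial $L$ such that every arc of cost greater than $L$ satisfies condition (a). Call such an arc \emph{long}.

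Fix a sequence of slides for $x\to y$ as in Lemma~\ref{slides}, independently of $z$. If $\Gamma_0$ has no long arc, take $m=x$. Otherwise let $\Gamma_i$ be the last graph which has a long arc. If the arc $e$ which slides next is long, let $S$ be dual to $e$. If not, let $S$ be dual to any long arc of $\Gamma_i$. In either case $S$ is visible from $(x,y)$.

The complement of $e$ embeds in $\Gamma_{i+1}$ apart from the identification of two points, so its arcs have cost $O(L)$. Thus $S$ has an adapted basis in $\hull(x,y)\cap\hull(y,z)$. This is a tree basis of $\Gamma_i$, with $e$ replaced by $\hat e$ if $e$ is long. By Lemma~\ref{transfer}, $S$ also has an adapted basis in $\hull(x,z)$. Lemma~\ref{project} now shows that each of $x_S,y_S,z_S$ lies in the hulls of the two sides at the corresponding corner. Apply Step 1 in case (II) to these three bases.

Finally, $S$ is dual to edges of intermediate graphs for both $x\to y$ and $x\to z$. Collapsing the edges labelled in $A$ gives intermediate trees at distance at most two from $S$ in $\FS$. Since $m$ is adapted to $S$, the last assertion follows from Fact~\ref{FS}.
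\end{proof}

\begin{proposition}\label{central}
Let $k\ge2$. Each side of the triangle $x,y,z$ sees a basis in $[x,y]\cap[y,z]\cap[x,z]$ which is at bounded distance from a center of the triangle in $\FS$.
\end{proposition}

\begin{proof}
Consider the side $(x,y)$, normalized by $x$. Until its last fold, a slide preserves the splitting dual to the last edge of the sliding arc. So each slide has bounded diameter in $\FS$. By Fact~\ref{FS}, a tree basis $p\in[x,y]$ of some $\Gamma_i$ is near the center, and $p$ is visible.

Normalize by $p$ and apply Proposition~\ref{median} to $(p,y,z)$. We obtain a visible basis $p'\in[x,y]\cap[y,z]$. It is near the geodesics from $p$ to $y$ and from $p$ to $z$, while $p$ is near the geodesic from $y$ to $z$. Hence $p'$ is near $p$. Applying the proposition in the same way to $(p',x,z)$ gives the required basis.
\end{proof}

\section{Centroid Theorem: The distant case}\label{S5}

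A segment in a Grushko tree is \emph{$N$-recurrent} for a subgroup $B$ if it contains $N$ edges in one $B$-orbit. At least half of those edges are coherently oriented, and the subsegment which they span lies in the minimal subtree of $B$.

\subsection{Finding a recurrent segment}

Given normalized bases $m,m'$, define a segment $U$ in $T=\hT_{m'}$. If $A\ne1$, it is a longest image of an edge of $\hT_m$. If $A=1$, it is a longest fundamental domain among the axes of the elements $m_i$ and $m_im_j$.

If $U$ has polynomial length, then $m$ and $m'$ are close. For $A\ne1$ this is Lemma~\ref{inverse}. For $A=1$, Helly's theorem for subtrees gives a conjugate of $m$ of polynomial length, and we use Lemma~\ref{normal} as well.

\begin{lemma}\label{link}
Let $k\ge2$, and let $m,m'$ be at bounded distance in $\FS$. If $U$ is not $N$-recurrent for any factor, then its length is at most $(2N)^C$, with $C$ bounded.
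\end{lemma}

\begin{proof}
For a Grushko tree $R$, consider equivariant maps $f\colon R\to T$ which send natural vertices to vertices and natural edges to geodesics. Put
$$\tau(R)=\min_f\ \max_{e,\,g}\ \bigl(1+\operatorname{length}(f(e)\cap gU)\bigr),$$
where $e$ ranges over the natural edges and $g$ over $G$. Then $\tau(T)\le2$, while $\tau(\hT_m)$ is at least a definite fraction of the length of $U$. These two trees are joined by a bounded chain of Grushko trees in which consecutive terms $R,R'$ collapse to a common one-edge splitting $S$. It therefore suffices to prove that $\tau(R)\le CN\tau(R')$.

For a vertex $\nu$ of $S$, let $T_\nu\subset T$ be the minimal subtree of its stabilizer. If $T_\nu$ is a line, regard its fundamental domains as natural edges. For adjacent vertices $\nu,\nu'$, call a shortest path from $T_\nu$ to $T_{\nu'}$ a bridge.

For any map $f\colon R'\to T$ as above, each natural edge of $T_\nu$ is covered by boundedly many edge images. Indeed, the image of the part of $R'$ over $\nu$ contains $T_\nu$. The projections of its vertices cut a natural edge of $T_\nu$ into boundedly many subarcs, each of which lies in one edge image.

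The same is true of a bridge. It is covered by the image of the edge of $R'$ over $\nu\nu'$, together with the paths from the ends of that image to $T_\nu$ and $T_{\nu'}$. If $a$ lies over $\nu$, the path from $f(a)$ to $T_\nu$ lies in the image of $[a,ga]$, where $g\ne1$ fixes $\nu$ and moves $a$ across boundedly many natural edges.

Thus bridges and natural edges of $T_\nu$ meet translates of $U$ in length $O(\tau(R'))$. A translate of $U$ crosses $O(N)$ natural edges of $T_\nu$, so it meets $T_\nu$ in length $O(N\tau(R'))$. Now map each natural vertex of $R$ over $\nu$ into $T_\nu$. Each edge image lies in the union of two of these subtrees and a bridge, which proves the inequality.
\end{proof}

\subsection{Nonrecurrent segments cross every splitting}

\begin{lemma}\label{cross}
Let $R_0$ be a Grushko tree and $R$ a free splitting of a noncyclic group $G$, both with natural edges of length one. Let $f\colon R_0\to R$ be equivariant and $L$-Lipschitz. Let $\sigma\subset R_0$ be a segment with endpoints $p,q$ which is not $N$-recurrent for any factor. Then
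$$d(p,q)\le(2LN)^C\,(d(fp,fq)+1),$$
with $C$ bounded.
\end{lemma}

\begin{proof}
We may assume that $f$ is simplicial on a subdivision with $O(L)$ orbits of edges. Factor it as a collapse followed by folds of single edges. The system of elliptic subgroups changes boundedly many times. Between these changes, Lemma~\ref{inverse} gives an inequality of the required form. A fold which changes the system can be performed by folding half-edges, which does not change it, and then collapsing the other halves. So it suffices to treat a collapse.

Let $\sigma'$ be the geodesic between the images of $p$ and $q$ just before the collapse. The stabilizer $B$ of a collapsed component is a factor or is trivial, and the component has $O(L)$ orbits of edges under $B$. Every edge of $\sigma'$ is covered by an edge of $\sigma$, and every edge has $O(L)$ preimages in $R_0$. Hence $\sigma'$ contains $O(L^2N)$ edges of the component. The collapse therefore divides one plus the length of $\sigma'$ by at most $O(L^2N)$.
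\end{proof}

\subsection{A minimal recurrent factor is visible}

\begin{proposition}\label{distant}
Let $k\ge2$, and let $m,m'\in[x,y]\cap[y,z]\cap[x,z]$ be normalized bases at bounded distance in $\FS$. Then either $m$ and $m'$ are close, or the Centroid Theorem holds for $x,y,z$.
\end{proposition}

\begin{proof}
Choose polynomials $N_1,N_2,\dots,N_n$, each sufficiently large in terms of the previous one. Since the words involved are small, we can take $N_1$ so large that $U$ is not $N_1$-recurrent for a cyclic group or a conjugate of $A$.

If $U$ is not $N_n$-recurrent for any factor, then $m$ and $m'$ are close, by Lemma~\ref{link}. Otherwise let $j$ be least such that $U$ is $N_j$-recurrent for a factor $B$ of rank $j$. Then $B$ is noncyclic and is not conjugate to $A$.

\emph{Step 1: Elements of $B$ in the three hulls.} Let $R_0\subset T$ be the minimal subtree of $B$. Let $\sigma\subset U\cap R_0$ be a segment which joins a vertex to one of its $B$-translates and contains at least $N_j/3$ edges of one $B$-orbit. Consider the corresponding path in the Stallings core of $B$ in the basis $m'$. This path crosses every edge, except perhaps the petals of a copy of the rose of $A$. Otherwise a proper subgraph would give a factor of smaller rank for which $U$ is $N_{j-1}$-recurrent.

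So the label of each natural edge of the core is a letter or a product of two subwords of the word read along $U$. After conjugating $B$, we obtain a tree basis $b$ of $B$, and an element $g\in B$ which closes up $\sigma$ through the spanning tree, all lying in $\hull(m,m')$. They lie in the hull of each side, with exponents which do not depend on the $N_i$. Conclusion (2) of the Centroid Theorem follows from the remark after Lemma~\ref{support}.

Let $R$ be any free splitting of $B$, with natural edges of length one, and let $o\in R$. If the elements of $b$ move $o$ by at most $L$, there is an $O(L)$-Lipschitz equivariant map $R_0\to R$ taking the lifted spanning tree within $O(L)$ of $o$. Apply Lemma~\ref{cross} to the group $B$, with $N=N_{j-1}$. Given any polynomial $L$, we can choose $N_j$ so that
\begin{equation}\tag{$**$}
\text{some element of }b\cup\{g\}\text{ moves }o\text{ by more than }L.
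\end{equation}

\emph{Step 2: Building $B$ from one side.} We show that the conjugacy class of $B$ is visible from $(x,y)$. Let $\cB^*$ be the least free factor system carrying $A$ and $B$. Start with the system consisting of $A$, which is empty if $A=1$. Chains of free factor systems have bounded length. So it suffices to enlarge any small visible system $\cB$, which carries $A$ and is strictly below $\cB^*$, to another small visible system carried by $\cB^*$.

Using only $x$ and $\cB$, choose a small free basis which exhibits $\cB$. In its rose, move the subroses of $\cB$ away from the base vertex along new edges. Let $T_\cB$ be the universal cover of this graph with the lifts of these subroses collapsed. The elements of $x\cup y$ are represented by small edge paths. By Lemma~\ref{hull}, the path of each element of $b\cup\{g\}$ is a concatenation of polynomially many single edges and subpaths of those paths.

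The minimal subtree $R\subset T_\cB$ of $B$ is a free splitting of $B$. Let $o$ be the projection of the base vertex to $R$. By $(**)$, with $L$ a sufficiently large polynomial, a translate of the path of an element of $x\cup y$ crosses more than any prescribed bounded number of natural edges of $R$.

Order the boundedly many $B$-orbits of oriented natural edges of $R$ by their lengths in $T_\cB$. In any sufficiently long sequence over a bounded ordered alphabet, some letter occurs twice within bounded distance with no larger letter in between; this follows by induction on the alphabet. So the path crosses a natural edge $e$ and then $\gamma e$, where $\gamma\in B$ is hyperbolic in $T_\cB$ and has translation length at most a bounded multiple of the length of $e$. Apply Lemma~\ref{words}(4), counting the uncollapsed edges. It shows that the conjugacy class of $\gamma$ is visible.

The least free factor system carrying $\cB$ and $\gamma$ is therefore visible. It is strictly larger than $\cB$, it is carried by $\cB^*$, and it is small by Lemma~\ref{support}. None of the exponents in this step depends on $N_j$, so the choice of $L$ is not circular. The same argument applies to the other two sides.
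\end{proof}

\section{Centroid Theorem: The close case}\label{S6}

\subsection{Counting intermediate trees}

\begin{lemma}\label{lists}\hfill
\begin{enumerate}
\item Fix polynomially many $G$-orbits of pairs of oriented edges of $\hT_y$. Consider the intermediate trees over $\hT_y$, with arbitrary source, in which the two end edges of each natural edge, and any two edges at a non-base branch vertex, map to one of these pairs. There are polynomially many such trees.
\item An intermediate tree for $x\to y$ with polynomially many orbits of edges is visible from $(x,y)$. Each spanning tree of its quotient gives a small basis close to $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the quotient graph open at its base vertex, and lift a spanning tree of each component together with the remaining edges. Edge stabilizers are trivial. So boundedly many of the given pairs determine the images of these lifts up to translation, and also the group elements which glue them. Each cut end is attached to the unique base vertex with the same image. This proves (1).

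For (2), count the letters outside $A$. Each natural edge is crossed by the image of an edge of $\hT_x$, so Lemma~\ref{words}(3) leaves polynomially many possibilities for its label. At a non-base vertex, the turns taken by the images of edges of $\hT_x$ connect all the directions. Otherwise the connected tree $\hT_x$ would map onto the disconnected space obtained by splitting that vertex. Each turn taken is a subword of weight two. So every turn is a product of boundedly many turns from a polynomial list, and (1) applies. This description also proves the last assertion.
\end{proof}

\subsection{Agreement at one corner}

\begin{proposition}\label{corner}
Suppose that $m_1$ and $m_2$ are close. For each basis $x$ there is a small basis $x'$, close to both, which is visible from $(x,m_1)$ and from $(x,m_2)$.
\end{proposition}

\begin{proof}
We use the induction of Section~\ref{S4}. If $k=0$ or $n=1$, take $x'=x$.

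Suppose first that the three bases are given by parts and points. Choose the parts of $x'$ by induction. For each kind of point, write $o_x^{-1}o_{m_1}$ and $o_x^{-1}o_{m_2}$ in the first part of $x'$. Define $o$ so that $o_x^{-1}o$ is their longest common prefix which is empty or ends in a letter outside $A$. By (P1), each $o^{-1}o_{m_i}$ has polynomial relative length. That length determines $o$ from either of the two words. So the assembled basis $x'$ is as required.

We may now assume that the bases are normalized by $x$. Since $m_1$ and $m_2$ are close, the shadows in $\hT_{m_1}$ of the edges of $\hT_{m_2}$ have diameter at most some polynomial $D$. Let $L=3k(2D+3)$. If the total relative length of $x$ in $m_1$ is at most $L$, take $x'=x$.

Otherwise fold $\hT_x$ toward $\hT_{m_1}$ until there are exactly $L$ orbits of edges. The resulting tree $R$ has a natural edge satisfying Lemma~\ref{transfer}(a). Let $S$ be the dual splitting, and let $R'$ be the resulting intermediate tree for $x\to m_2$.

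In the proof of that lemma, each tree $K_\nu$ is spanned by the points of $G/A$ and the cut points which belong to $\nu$. These form at most three orbits under the stabilizer of $\nu$. The corresponding points of $R$ are connected up by the translates of boundedly many paths of polynomial length. The same is then true in $\hT_{m_2}$, because $m_1$ and $m_2$ are close and the path of each witness $h$ contains the corresponding edge $\eps$. Thus $R'$ has polynomially many orbits of edges.

By Lemma~\ref{lists}(2), each pair $(x,m_i)$ sees $S$, together with a small adapted basis $w_i$ close to $m_i$. Both pairs therefore see $x_S$. Apply the assembly argument to $x_S,w_1,w_2$.
\end{proof}

\subsection{Triangles with close vertices}

\begin{proposition}\label{close}
Let $k\ge2$, and let $x,y,z$ be pairwise close. Then some one-edge splitting is visible from each pair and has a small adapted basis. When $A=1$, the lists depend only on conjugacy classes.
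\end{proposition}

\begin{proof}
Normalize by $x$. All shadows have polynomial size, because each is spanned by polynomially many edges at polynomial distance from one another. Since edge stabilizers are trivial, it follows that each edge lies in polynomially many shadows.

\emph{Step 1: The normalization is visible.} Let $A=1$. We check that the side $(y,z)$ sees its normalized pair up to simultaneous conjugation. Start with any close representatives, and let $u_y,u_z$ be the medians of $\xi$ in their Cayley trees. Then $u_y$ lies in the union of the shadows $\Sh_y(h)$ of the edges $h$ at $u_z$. Otherwise two of the three rays from $u_y$ to $\xi$ would miss this subtree, and two points of $\xi$ would lie in one direction at $u_z$ in $T_z$. So there are polynomially many possibilities for $u_z^{-1}u_y$.

\emph{Step 2: An order of folding.} Subdivide $\hT_x$ over $\hT_y$. Among the pairs of vertices which have the same image and are not yet identified, choose a pair at least distance in $\hT_x$, and identify it equivariantly. Repeat until $\hT_y$ is reached.

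Each step is a single fold. Indeed, by minimality no interior vertex of the path joining the pair has the same image as its ends. So the first and last edges have the same image, and their inner endpoints are already identified. This order has the following property.
\begin{itemize}
\item[(D)] If a non-base vertex of one of these trees maps to $s\in G/A$, then its preimage lies in a single direction at the vertex $s$ of $\hT_x$.
\end{itemize}
For if two preimages of $s$ lie in different directions, then each is closer to $s$ than to the other. So they never form a chosen pair.

\emph{Step 3: Choosing the splitting.} Let $d$ be the path metric, possibly infinite, of the graph whose vertices are the edges of $\hT_y$, two being adjacent if they lie in a common shadow of an edge of $\hT_z$. Balls of bounded radius have polynomial size. Pull $d$ back to the edges of each intermediate tree $R$. Two edges are separated exactly when $d>1$.

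Let $\lambda(R)$ be the largest distance between two edges which lie in one natural edge or which share a non-base vertex. If $\lambda(R)$ is bounded, then $R$ is visible from $(y,z)$, by Lemma~\ref{lists}(1). Let $c=2k+1$, which bounds the valence of non-base vertices. Call a non-base vertex \emph{wide} if two of its edges have distance greater than $c$. The edges at a wide vertex fall into at least two classes under the equivalence relation generated by $d\le1$.

If $\lambda(\hT_x)\le c+2$, then $\hT_x$ is visible from all three pairs, and any one-edge collapse will do. Otherwise let $R$ be the last tree in the sequence with $\lambda(R)>c+2$, and let $R^+$ be the next one. The fold $R\to R^+$ identifies at most one orbit of non-base vertices with base vertices. Away from this orbit, turns at non-base vertices map to such turns, and arcs map to paths which cross boundedly many natural edges and have no base vertex in their interiors. There are two cases.

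Suppose first that no wide vertex is identified with a base vertex. Then $\lambda(R)$ is bounded, so $R$ is visible from $(y,z)$. If $R$ has a wide vertex, blow it up by separating one class from the others, and let $S$ be dual to the new edge. If it has none, then some natural edge contains edges $\eps_1,\eps_2$ with $d(\eps_1,\eps_2)>c+2$. The first edge $\eps$ between them with $d(\eps_1,\eps)>1$ also satisfies $d(\eps,\eps_2)>1$. Let $S$ be dual to this natural edge. In both situations $S$ is visible from $(y,z)$.

Suppose next that a wide vertex $v$ is identified with a base vertex. Choose a class $Q$ at $v$ which does not contain the folded edge ending at $v$. Blow up $v$ by separating $Q$ from the other edges, and let $S$ be dual to the new edge. The fold can still be performed, since the two folded edges have distance zero. The result is the blow-up of $R^+$ which pulls the images of the edges of $Q$ off a base vertex. These edges form a set of bounded size and bounded $d$-diameter. As $R^+$ is visible from $(y,z)$, so is $S$.

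In all cases, Lemma~\ref{lists}(2) applied to $R$ shows that $S$ is visible from $(x,y)$ and has a small adapted basis.

\emph{Step 4: Visibility from $(x,z)$.} Lemma~\ref{transfer} applies to $S$. The resulting tree $R'$ is visible from $(x,z)$, by Lemma~\ref{lists}(2). If $S$ is dual to an edge of $R'$, or comes from a blow-up at a vertex with trivial stabilizer, then there are boundedly many choices for $S$.

The remaining possibility is that $A\ne1$ and that, in case (b), the blow-up takes place at the base vertex $s$. Then the given edge of $S$ joins the vertex $\nu$ to which $s$ belongs to another vertex $\nu'$. The blow-up pulls off $s$ the boundedly many edges of $K_{\nu'}$ at its cut point.

The components of $\hT_x$ belonging to $\nu'$ are separated from $s$ by the crossings of this edge of $S$. By (D), they all lie beyond a single edge $\eta$ of $\hT_x$ at $s$. So each edge which is pulled off maps to an edge of $\hT_z$ leading from $s$ toward a point of $G/A$ beyond $\eta$. Such an edge lies in $\Sh_z(\eta)$. There are boundedly many orbits of choices for $\eta$, and its shadow has polynomial size. Hence $S$ is visible.
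\end{proof}

\subsection{Proof of the Centroid Theorem}

By Proposition~\ref{central}, the three sides see bases $m_{xy},m_{yz},m_{xz}$ which lie in $[x,y]\cap[y,z]\cap[x,z]$ and are at bounded distance from one another in $\FS$. By Proposition~\ref{distant}, we may assume that they are pairwise close after normalization. By Lemma~\ref{normal} this does not depend on the normalization.

Normalize by $x$, and apply Proposition~\ref{corner} to $x,m_{xy},m_{xz}$. This gives a small basis $x'$ which is visible from both sides at $x$. Construct $y'$ and $z'$ in the same way. After a common normalization, $x',y',z'$ are pairwise close. Each side of the original triangle sees the corresponding side of the new one, up to conjugacy of the bases when $A=1$.

Proposition~\ref{close} now gives a one-edge splitting $S$ which is visible from all three original sides and has a small adapted basis. Since $k\ge2$, some vertex group $B$ of $S$ is not conjugate to $A$, and it can be chosen noncyclic unless $n=2$. This factor satisfies both conclusions of the Centroid Theorem. The proof of Theorem A is also complete. \qed

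\end{document}
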